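\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\aaa}{\mathbf a}
\newcommand{\mm}{\mathbf m}
\newcommand{\GG}{\mathsf G}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Imaginary geometry for dimers with arbitrary flat boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study uniform dimers on simply connected subgraphs of $\Z^2$ whose boundary is flat, but otherwise arbitrary at the microscopic scale. The class includes domains of bounded boundary height, and domains with an unbounded number of non-Temperleyan corners. We prove that, along subsequences and in the interior, the forest given by Temperley's map converges to the $\kappa=2$ flow lines of a Gaussian free field plus a harmonic function. That function is the only trace left by the boundary. This follows from a Cameron--Martin theorem that holds on the lattice: on macroscopic compact sets, the forest is close in total variation to a uniform spanning tree weighted by the exponential of a linear functional of its winding.
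\end{abstract}

\tableofcontents

\section{Introduction}

A dimer cover of a subgraph of $\Z^2$ has two classical geometric descriptions. One is Thurston's height function. The other is a spanning forest, obtained by doubling the dimers that start on a sublattice of index four. For the boundary conditions called Temperleyan, this forest is a wired uniform spanning tree (UST) \cite{KPW}. Its branches converge to SLE$_2$ \cite{LSW}, and the height converges to the Gaussian free field (GFF) \cite{K00,K01}. The two limits are tied together by imaginary geometry: the branches are flow lines of the field \cite{BLR}.

Moving a boundary arc by one lattice step destroys the UST structure. Berestycki and Liu \cite{BL} showed that the picture survives a fixed number of such defects, under a restriction on their arrangement. The branches then converge to flow lines of a GFF whose boundary values jump at each defect. A general boundary has of the order of $1/\delta$ defects at mesh size $\delta$. The forest is then a UST conditioned on an event of exponentially small probability, and one may ask whether any imaginary geometry remains. We show that it does, and that the agreement holds even at the lattice level.

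\paragraph{Domains.} The black vertices of $\Z^2$ are $B_0=(2\Z)^2$ and $B_1=B_0+(1,1)$. The white vertices are $W_0=B_0+(1,0)$ and $W_1=B_0+(0,1)$. A \textbf{domain} $D$ is the part of $\Z^2$ on or inside a simple cycle $\partial D$. We always assume that each edge of $D$ belongs to some dimer cover; edges that belong to none merely split the model into independent pieces.

Sample a cover uniformly. From each $x\in B_0$, matched with $w$, draw an arrow to $2w-x$. The arrows form the \textbf{Temperleyan forest}. They contain no cycle, since a cycle would surround an odd number of vertices. Following them from $x$ gives the \textbf{branch} of $x$. The height function $h$ is defined on faces by
\[
h(f')-h(f)=2\pi\left(\tfrac14-\mathbf 1_e\right)
\]
when the step from $f$ to $f'$ crosses the edge $e$ with its black endpoint on the left. Here $\mathbf 1_e$ indicates a dimer. With this normalisation $h$ measures the winding of the branches.

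Travel counterclockwise along $\partial D$ from a base point to a vertex $v$. Let $\vartheta(v)$ be the sum of the turning angles, and $\vartheta_\circ(v)$ the sum of those at white vertices. The boundary height is $\vartheta-2\vartheta_\circ$ up to a bounded error. Write $d(x)$ for the distance from $x$ to $\partial D$. Our flatness condition, with a constant $M$, is the following.

\begin{quote}
\textbf{(B)} There is a harmonic function $\Psi$ in the interior of $D$ such that $|\nabla\Psi|\le M/d$, and such that $|\vartheta_\circ(v)-\Psi(f)|\le M$ whenever $f$ is the centre of a face of $D$ with a corner at $v\in\partial D$.
\end{quote}

It holds with $\Psi=0$ if $\vartheta_\circ$ is bounded. This covers piecewise Temperleyan domains, with any arrangement of corners. It also holds whenever the boundary height is bounded (see Section~\ref{s:conf}), for instance for polygons made of $2\times2$ blocks. It allows boundary heights of order $\log(1/\delta)$, and it asks for no smoothness.

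Throughout, $\Omega\ni0$ is a bounded Jordan domain. The domains $D_\delta$ satisfy (B) with the same $M$, and $\delta D_\delta\to\Omega$ in the Carath\'eodory sense with respect to $0$. Let $\Omega_r$ be the image of the disc of radius $r<1$ under a conformal map from the unit disc to $\Omega$ that fixes $0$. Let $h_\Omega$ be the Dirichlet GFF with covariance $-\log|x-y|+O(1)$, and put $\chi=1/\sqrt2$.

\begin{theorem}\label{t:IG}
Every sequence $\delta\to0$ has a subsequence for which there is a harmonic function $u$ on $\Omega$ with the following property. For all $x_1,\dots,x_k\in\Omega$ and all but countably many $r<1$, the rescaled branches started near $x_1,\dots,x_k$ and stopped on leaving $\Omega_r$ converge jointly in law, uniformly up to parametrisation. Their limits are the $\kappa=2$ flow lines of $h_\Omega+u$ from these points, stopped in the same way.
\end{theorem}

Subsequences are needed because $u$ depends on the microscopic boundary, as \cite{BL} already shows. Formula \eqref{e:u} expresses $u$ through one column of the inverse Kasteleyn matrix.

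\paragraph{A Cameron--Martin theorem on the lattice.} In the continuum, the laws of $h_\Omega+u$ for different $u$ are equivalent on compact sets, with an explicit density. Our second result is the same statement for the discrete forests.

Let $T_\delta$ be a Temperleyan approximation of $\Omega$ whose marked boundary point tends to $\aaa\in\partial\Omega$, and let $\PP_T$ be its dimer measure. The forest under $\PP_T$ is a wired UST. It converges to the flow lines of $h_\Omega+u_\aaa$, for an explicit harmonic function $u_\aaa$ (Section~\ref{s:T}). For $g\in C_c^\infty(\Omega)$ define $\PP^g$ by
\begin{equation}\label{e:tilt}
\frac{d\PP^g}{d\PP_T}\ \propto\ e^{X_g},\qquad
X_g=\frac{\chi}{2\pi}\sum_{f\sim f'}\big(g(\delta f')-g(\delta f)\big)\big(h(f')-h(f)\big).
\end{equation}

\begin{theorem}\label{t:CM}
Along the subsequence of Theorem~\ref{t:IG}, there is $\aaa\in\partial\Omega$ such that the following holds. Let $r<1$, and let $g$ agree with $u-u_\aaa$ near $\overline{\Omega_r}$. Consider the collection of all the arrows starting in $\delta^{-1}\Omega_r$. The total variation distance between its law in $D_\delta$ and its law under $\PP^g$ tends to $0$. Moreover, its law in $D_\delta$ has a density with respect to its law under $\PP_T$ that is bounded uniformly in $\delta$.
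\end{theorem}

So two boundary conditions with the same $u$ cannot be told apart by any test on the arrows in a compact set, although there are of the order of $\delta^{-2}$ of them. Also, every property that holds with probability tending to one for the UST in a compact set holds for the forest in $D_\delta$.

\paragraph{The function $u$.} The proofs give two further statements, which help to identify $u$. We extend $h$ as a constant on each face, rescale it to $\Omega$, and write $(h,\psi)=\int h\psi$.

\begin{theorem}\label{t:h}
Along the same subsequence, for every $\psi\in C_c^\infty(\Omega)$ with $\int\psi=0$, the variable $(h,\psi)$ converges to $\chi^{-1}(h_\Omega+u,\psi)$ in law and in all moments.
\end{theorem}

\begin{corollary}\label{c:pw}
Suppose that the number of white corners of $\partial D_\delta$ is bounded, and that they converge as prime ends. Then $u-u_\aaa$ is bounded, with piecewise constant boundary values. These values lie in $2\pi\chi\Z$ on the arcs whose black vertices are in $B_1$, and in $\pi\chi+2\pi\chi\Z$ on the other arcs. In counterclockwise order they jump by $-\pi\chi$ at a convex white corner, by $\pi\chi$ at a concave one, and by $2\pi\chi$ at $\aaa$.
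\end{corollary}

This is the boundary data found in \cite{BL}, now with no restriction on the concave corners.

\paragraph{Earlier work.} To our knowledge, convergence of this forest to flow lines was known only for Temperleyan boundaries \cite{LSW,BLR} and for the piecewise Temperleyan ones of \cite{BL}. We know of no earlier comparison in total variation, at the macroscopic scale, between different boundary conditions. More is known about the height function. For flat boundaries see \cite{K01,R18,R20}. For limit shapes that are not flat see \cite{K08} and the recent works \cite{BGG,H26} on polygons. Chelkak and Deiman \cite{CD} single out domains made of $2\times2$ blocks as an example beyond the reach of the existing methods.

Our results are narrower than those of \cite{BL} in two respects. We treat only the square lattice, and we do not follow the branches up to the boundary.

\paragraph{Method.} A column of the inverse Kasteleyn matrix with its source on the boundary is a discrete holomorphic function. It has no zeros, and its argument on $\partial D$ is $-\vartheta_\circ$ up to a bounded error. In Section~\ref{s:arg} a comparison principle for arguments turns this into regularity at every scale. In Section~\ref{s:K} we deduce that the whole inverse matrix is asymptotically the Temperleyan one, conjugated by a holomorphic function. The main point there is to exclude a boundary layer. In Section~\ref{s:forest} we write the ratio of the probabilities of a complete pattern of arrows as a Fredholm determinant, whose kernel is bounded uniformly in the pattern. Section~\ref{s:h} treats the winding field.

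Several tools come from elsewhere. The primitives in Section~\ref{s:K} and their maximum principle are those of T-graphs \cite{KS,K08,CLR}. The map $\hat F$ below is a variant of the square tiling of \cite{BSST}, and counting its zeros by a degree is in the spirit of \cite{GGT}. Reading an exponential weight as a twisted $\bar\partial$ operator follows Dub\'edat \cite{D15}. A determinantal comparison of forest laws, of fixed size, appears in \cite[Section 4]{BL}.

\section{Preliminaries}

We identify $\Z^2$ with a subset of $\mathbb C$, and faces with their centres. Constants $c,C$ may depend on $M$. In macroscopic statements they may also depend on the compact sets and test functions involved.

\subsection{The Kasteleyn matrix}

Put $\eta=1$ on $B_0\cup W_0$ and $\eta=i$ on $B_1\cup W_1$. For each edge $(w,b)$ let
\[
K(w,b)=\eta_w(b-w)\eta_b\in\{\pm1\}.
\]
The product around each face is $-1$, so $K$ is a Kasteleyn matrix. The edges $(w_j,b_j)$ are all dimers with probability $\det[K(w_j,b_j)K^{-1}(b_l,w_j)]_{j,l}$ \cite{K97}. The same formula holds with positive edge weights. Our assumption on the edges of $D$ implies that $D$ minus any black and any white vertex has a dimer cover \cite[Theorem 4.1.1]{LP}. The full-plane inverse satisfies \cite{K00}
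\begin{equation}\label{e:K0}
K_0^{-1}(b,w)=\Re\frac{\bar\eta_b\bar\eta_w}{\pi(b-w)}+O(|b-w|^{-2}).
\end{equation}

A real function $F$ on black vertices is \textbf{holomorphic} at $w$ if $(KF)(w)=0$. A holomorphic function is discrete harmonic on each of $B_0$ and $B_1$. We use freely the Harnack inequality, gradient estimates and compactness for such functions.

For a face $f$ with black corners $b_0\in B_0$ and $b_1\in B_1$, put $\hat F(f)=F(b_0)+iF(b_1)$. The \textbf{square} of a vertex is the unit square centred at it. Its corners are faces, and we extend $\hat F$ to it bilinearly. Then:
\begin{itemize}
\item on the square of a white vertex where $F$ is holomorphic, $\hat F$ is complex affine;
\item on the square of a black vertex, one coordinate of $\hat F$ is constant.
\end{itemize}
For a function $G$ on white vertices we exchange the colours, and put $\hat G(f)=G(w_0)+iG(w_1)$.

Given $F$ and $G$, assign the number $G(w)K(w,b)F(b)$ to the step that crosses $(w,b)$ with $b$ on the left, and its opposite to the reverse step. This form is closed around every vertex where the relevant function is holomorphic. We call its integral $A$ a \textbf{primitive} of $GKF$. Steps across $\partial D$ are allowed, and they give the boundary values of $A$. Two consecutive steps in the direction $s\in\{\pm1,\pm i\}$ change $A$ by $-\Im(\hat F\hat Gs)$, up to an error controlled by the variation of $\hat F$ and $\hat G$. So, where these vary slowly,
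\begin{equation}\label{e:dA}
dA\approx-\tfrac12\Im(\hat F\hat G\,dz).
\end{equation}

\subsection{Conformal estimates}\label{s:conf}

Let $\Phi$ map the interior of $D$ conformally to the unit disc, and let $\rho(x)$ be the conformal radius at $x$. We use the following standard facts \cite{P}:
\begin{equation}\label{e:koebe}
d\le\rho\le4d,\qquad \Delta\log\rho=-4\rho^{-2},\qquad |\nabla\arg\Phi'|\le C/d,\qquad|\nabla^3\rho^{-1/2}|\le Cd^{-7/2}.
\end{equation}
By Beurling's estimate, if $\Phi(x)=0$, then a path in $D$ of diameter $\ell$ that reaches $\partial D$ has an image of diameter at most $C(\ell/d(x))^{1/2}$.

On $\partial D$ the function $\vartheta+\arg\Phi'$ equals $\arg\Phi$ plus a constant. Reflect $\Phi$ across a boundary edge and apply the distortion theorem. This shows that $\vartheta(v)+\arg\Phi'(f)$ is constant up to $O(1)$, for faces $f$ with a corner at $v\in\partial D$.

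Two consequences follow. First, a bounded boundary height implies (B), with $\Psi=-\frac12\arg\Phi'$ plus a constant. Second, (B) is symmetric in the colours: the black turning $\vartheta-\vartheta_\circ$ satisfies it with $-\arg\Phi'-\Psi$ plus a constant.

\subsection{Coupling of the uniform spanning tree and the GFF}\label{s:T}

The graph $T_\delta$ is a lattice polygon with all its corners in $B_1$, approximating $\delta^{-1}\Omega$ from inside, from which one boundary vertex of $B_1$ is removed. After rescaling, this vertex tends to $\aaa$. Let $\varphi$ map $\Omega$ to the upper half-plane with $\varphi(\aaa)=\infty$. Put $u_\aaa=-\chi\arg\varphi'+\text{const}$. The constant depends only on the convention for the angle of a flow line, and we fix it so that the following holds.

\begin{theorem}[{\cite{BLR}, building on \cite{LSW,D09,MS}}]\label{t:BLR}
Under $\PP_T$, the rescaled branches from finitely many points and the field $h-\E h$ converge jointly in law to the flow lines of $h_\Omega+u_\aaa$ and to $h_\Omega/\chi$. The field converges as a distribution, and the moments of $(h-\E h,\psi)$ converge for every test function $\psi$.
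\end{theorem}

A flow line stopped on leaving a compact set is a measurable function of the field in any neighbourhood of that set \cite{MS}. For harmonic $u$, the laws of $h_\Omega+u$ and $h_\Omega+u_\aaa$ are equivalent on relatively compact sets. This defines the flow lines in Theorem~\ref{t:IG}.

\section{The argument of a discrete holomorphic function}\label{s:arg}

\subsection{A comparison principle}

\begin{lemma}\label{l:deg}
Let $V$ be a bounded open set, $F$ holomorphic near $\overline V$, and $\hat F\ne0$ on $\partial V$. Then the degree of $\hat F$ on $V$ at $0$ is nonnegative. It is positive if $\hat F$ vanishes in $V$.
\end{lemma}

\begin{proof}
For almost every small $z$, all the preimages of $z$ lie inside white squares on which $\hat F$ is complex affine and not constant. The degree is therefore the number of these preimages.

Suppose that $\hat F$ vanishes in $V$, and let $Z$ be a component of its zero set. Level sets of a bilinear function reach the boundary of the square, so $Z$ meets a white square. If $\hat F$ were constant on every white square meeting $Z$, then $Z$ would spread from each white square to its diagonal neighbours and would reach $\partial V$. So $Z$ meets a white square where $\hat F$ is not constant. This gives a preimage for a set of arbitrarily small $z$ of positive measure.
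\end{proof}

\begin{lemma}\label{l:comp}
Let $V\subset B(x,r)$ be open. Let $F$ be holomorphic near $\overline V$, with $\hat F\neq0$ on $\overline V$ and a continuous argument $\theta$. Let $H$ be harmonic on $B(x,2r)$, with oscillation at most $L$. If $r\ge r_0(L)$ and $\theta\le H$ on $\partial V$, then $\theta\le H+C(L)/r$ in $V$. The same holds with the inequalities reversed and $-C(L)/r$ in place of $C(L)/r$.
\end{lemma}

\begin{proof}
Let $\mathfrak f$ be holomorphic with $\arg\mathfrak f=H+\eps$ and $|\mathfrak f(x)|=1$. It is bounded above and below on $B(x,7r/4)$. The function $F_0(b)=\Re(\bar\eta_b\mathfrak f(b))$ has $KF_0=O(r^{-3})$ on $B(x,3r/2)$. Subtract the image of this error under $K_0^{-1}$. We obtain a holomorphic $F'$ with $\hat F'=\mathfrak f+O(1/r)$ on $B(x,r)$. For a suitable $\eps=C(L)/r$, its argument satisfies $H<\theta'<H+2\eps$.

Suppose that $\theta\ge\theta'$ at some point of $V$. Choose $t\in(0,\pi)$ with $\theta-\theta'<-t$ on $\partial V$. Let $V'$ be the component of $\{\theta-\theta'>-t\}$ containing that point. On $\partial V'$ the vectors $\hat F$ and $\hat F'$ are not parallel. So the degree of $\hat F-s\hat F'$ on $V'$ is the same for all real $s$, and it is zero at $s=0$. But $V'$ contains a point where $\theta=\theta'$, and $\hat F-s\hat F'$ vanishes there for some $s$. This contradicts Lemma~\ref{l:deg}.
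\end{proof}

\subsection{Sources on the boundary}

Fix a white vertex $a\in\partial D$ and a black vertex $a'\in\partial D$. For the rest of this section put
\[
F=K^{-1}(\cdot,a),\qquad G=K^{-1}(a',\cdot).
\]
Everything that we prove for $F$ holds for $G$, by the symmetry of (B).

Let $X$ be the complex formed by the faces of $D$, the steps between them, and the squares of the interior vertices. For each concave white corner $w\ne a$, glue on the square of $w$ along its two inner sides. The complex $X$ is contractible, and $\hat F$ is defined on it.

\begin{lemma}\label{l:zero}
The map $\hat F$ does not vanish on $X$. Its argument $\theta$ satisfies $\theta(f)=-\vartheta_\circ(v)+\mathrm{const}+O(1)$ for each face $f$ with a corner at $v\in\partial D$.
\end{lemma}

\begin{proof}
Let $b,w,b'$ be consecutive on $\partial D$, with $w\ne a$ white. Add edges $ab$ and $ab'$ outside $D$, so that $a,b,w,b'$ bound a face, and extend the Kasteleyn signs to them. Kasteleyn's theorem shows that $K(a,b)F(b)$ is the number of covers of $D\setminus\{a,b\}$ divided by that of $D$. So it is positive, and the same holds for $b'$. The sign condition on the new face gives
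\[
K(w,b)F(b)\cdot K(w,b')F(b')<0.
\]
Let $\theta_b$ be the argument of $\eta_bF(b)$, and $\tau_w$ the turning angle at $w$. The inequality says that $\theta_{b'}=\theta_b-\tau_w$ modulo $2\pi$.

Follow the boundary of $X$. While it goes around $b$, the map $\hat F$ stays in the open half-plane centred on the direction $\theta_b$. We pass from $b$ to $b'$ in one of three ways.
\begin{itemize}
\item If $w$ is a convex corner, then $b$ and $b'$ share a face.
\item If $w$ is a concave corner, then they share the outer corner of the square of $w$.
\item If $\tau_w=0$, then the two half-planes agree, and the step between the two faces at $w$ stays in them.
\end{itemize}
In each case $\hat F\neq0$, and the continuous lift of $\theta_b$ changes by $-\tau_w$.

At $a$, each neighbour $b$ has $K(a,b)F(b)>0$, since this is the probability of an edge. So the lift increases by $\pi/2$ from each neighbour to the next, and by $\pi-\tau_a$ in all.

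Thus the total change of $\arg\hat F$ along the boundary of $X$ is $\pi-\sum_{w}\tau_w$, the sum being over the white vertices of $\partial D$. It is nonnegative by Lemma~\ref{l:deg}, applied to each two-dimensional block of $X$. In the same way, $G$ gives $\pi-\sum_b\tau_b\geq0$. The two numbers add up to zero, so both vanish. Lemma~\ref{l:deg} now shows that $\hat F$ has no zero, and we have computed its argument along the way.
\end{proof}

\begin{proposition}\label{p:bdd}
The function $\theta+\Psi$ has oscillation at most $C$ on the union of the set of faces and the set $\{d\ge2\}$.
\end{proposition}

\begin{proof}
Subtract the constant of Lemma~\ref{l:zero}. On each cell of $X$ the image of $\hat F$ is convex and avoids $0$, so $\theta$ varies by less than $\pi$. With (B), this gives $|\theta+\Psi|\le C(R)$ at the points with $d\le R$.

Let $x$ maximise $\theta+\Psi+\rho^{-1/2}$ on $\{d\ge2\}$, with value $m$, and write $d=d(x)$. By \eqref{e:koebe}, $\Delta\rho^{-1/2}\ge2\rho^{-5/2}$. Taylor's formula therefore gives a small constant $\eps$ and a harmonic quadratic polynomial $P$ such that
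\[
P(x)=\rho(x)^{-1/2},\qquad \rho^{-1/2}\ge P+cd^{-1/2}\quad\text{on }\partial B(x,\eps d).
\]
On this circle $\theta\le m-\Psi-P-cd^{-1/2}$. The right side is harmonic, with bounded oscillation on $B(x,2\eps d)$. Lemma~\ref{l:comp} gives $m\le m-cd^{-1/2}+C/d$. This is false once $d$ exceeds a constant $R$. Hence $m\le C$. The lower bound is symmetric.
\end{proof}

\subsection{Regularity}

\begin{proposition}\label{p:reg}
For every $\eps>0$ there is $R$ with the following property. If $d(x)\ge R$, then on $B(x,\frac34d(x))$ the function $\hat F/\hat F(x)$ is within $\eps$ of $e^{\mathfrak f}$, for some holomorphic $\mathfrak f$ with $|\mathfrak f|\le C$. The constant $C$ does not depend on $\eps$.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:bdd}, $\theta$ has bounded oscillation on $B(x,\frac{15}{16}d(x))$. Let $Q_s=y+[-sr,sr]^2$, with $Q_4$ inside this ball. Let $m\ge\pi/4$ be the oscillation of $\theta$ on $Q_4$. We claim that, for large $r$, the oscillation on $Q_1$ is at most $(1-c)m$.

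By symmetry we may assume that $\min_{Q_4}\theta=0$ and $\theta(y)\ge m/2$. By Lemma~\ref{l:comp} with constant $H$, a path on which $\theta\ge m/3$ joins $y$ to $\partial Q_4$. Use $y$ as origin and $r$ as unit. After a rotation, this path crosses $[-3,3]\times[2,3]$ from bottom to top. Consider the hook-shaped Jordan domain
\[
O=\big((-4,4)\times(2,3)\big)\cup\big((3,4)\times(0,3)\big)\cup\big((-\tfrac32,4)\times(-\tfrac32,\tfrac32)\big).
\]
In $O$, the crossing separates $Q_1$ from the end $\{-4\}\times[2,3]$. Harmonic polynomials approximate any continuous data on $\partial O$. So we can fix one, $p$, with $p\le1$ on $\overline O$, with $p\le0$ on $\partial O$ outside the end, and with $p\ge c$ on $Q_1$.

Take a component of $O$ minus the crossing that meets $Q_1$. On its boundary $\theta\ge mp/3$. Lemma~\ref{l:comp} gives $\theta\ge cm/3-C/r$ on $Q_1$, and the claim follows.

After a bounded number of iterations, $\theta$ has oscillation at most $\pi/4$ on $B(y,cd(x))$, for every $y\in B(x,\frac78d(x))$. On such a ball, one of $\pm F|_{B_0}$, $\pm F|_{B_1}$ is positive and comparable to $|\hat F|$. By the Harnack inequality, $|\hat F|/|\hat F(x)|$ is bounded above and below on $B(x,\frac78d(x))$. Bounded discrete holomorphic functions have holomorphic subsequential limits, and this concludes the proof.
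\end{proof}

The next lemma covers the last steps to the boundary.

\begin{lemma}\label{l:last}
Let $R$ be large, and let $R/2\le d(x)\le R$. There is a path of at most $CR$ steps from the face containing $x$ to the outside of $D$ with the following property. Unless $a$ or $a'$ is within graph distance $CR$ of $x$ in $D$, every edge $(w,b)$ crossed by the path satisfies
\[
|F(b)|\le C(R)|\hat F(x)|,\qquad |G(w)|\le C(R)|\hat G(x)|.
\]
\end{lemma}

\begin{proof}
Let $v$ be a vertex nearest to $x$. Layer $k$ is the set of vertices at $\ell^1$ distance $k$ from $v$. It has one colour, and consists of four corners and four diagonal sides. Let $n\asymp R$ be the first layer to meet $\partial D$.

A boundary vertex on a side of layer $n$ has two interior neighbours. It is therefore a concave corner, so all the side vertices of layer $n$ have degree four. Every boundary vertex of layer $n$ is joined by an edge of $\partial D$ to a side vertex of layer $n+1$. Take a shortest path through the layers that leaves $D$ across such an edge. It suffices to bound $F$ and $G$ on the layers up to $n$, and on the sides of layer $n+1$.

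Proposition~\ref{p:reg} gives the bounds up to layer $n/3$. Let $k\in(n/3,n+1]$ be a black layer, and suppose that $|F|\le m$ on layer $k-2$. Along the north-east side, write $b_{j+1}=b_j-1+i$. Holomorphicity at $w_j=b_j-1$ reads
\[
\eta_{b_{j+1}}F(b_{j+1})=i\,\eta_{b_j}F(b_j)+O(m).
\]
Suppose that $|F(b_j)|>Ckm$ for some $j$, with $C$ large. Then $\eta F$ turns by exactly $\pi/2$ at each step along the whole side. The square of $w_j$ belongs to $X$. As in Lemma~\ref{l:zero}, it follows that $\theta$ increases by $\pi k/2-O(1)$ along the faces between the $w_j$. But $\Psi$ varies by $O(\log n)$ on these faces, as one sees by integrating $\nabla\Psi$ along segments to $v$. For large $R$ this contradicts Proposition~\ref{p:bdd}.

So $|F|\le Ckm$ on this side, and likewise on the other three. If $k\le n$, the equations at the corners of layer $k-1$ then bound $F$ at the corners of layer $k$. Induction on $k$ gives the bound on $F$. The proof for $G$ is the same.
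\end{proof}

\section{Convergence of the inverse Kasteleyn matrix}\label{s:K}

We keep $F=K^{-1}(\cdot,a)$.

\subsection{Harmonic measure}

\begin{lemma}\label{l:max}
Let $G$ be a linear combination of rows $K^{-1}(b,\cdot)$. Let $S$ be a set of faces containing no cycle around any of these $b$, and let $A$ be a primitive of $GKF$ on $S$. Then $\max_SA$ is at most the largest value reached by $A$ after a step that leaves $S$.
\end{lemma}

\begin{proof}
By continuity we may replace the unit edge weights by generic weights close to one. Then no entry of $K^{-1}$ vanishes, since $D$ minus a black and a white vertex has a cover.

Let $f$ be a face, with black corners $b_0,b_1$. By the sign condition, exactly one white corner $w$ of $f$ has $K(w,b_0)K(w,b_1)F(b_0)F(b_1)>0$. The increments of $A$ from $f$ across $(w,b_0)$ and $(w,b_1)$ are then multiples of $G(w)$, with coefficients of opposite signs. So $A(f)$ is a strict convex combination of the values after these two steps, with weights that do not depend on $G$.

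If the lemma failed, the set of maximisers in $S$ would be closed under these steps. Take a primitive built from a row $K^{-1}(a',\cdot)$ with $a'\in\partial D$, and consider its maximum on that set. Both of its increments would vanish there. This is impossible, since no entry of $K^{-1}$ vanishes.
\end{proof}

Take $G=K^{-1}(a',\cdot)$ with $a'\in\partial D$. The primitive of $GKF/F(a')$ is single-valued. Its boundary values are constant on the two arcs between $a$ and $a'$, and they differ by one. Normalise it to be $0$ on the arc $I_0$ and $1$ on the arc $I_1$, and call it $q$. Then $0\le q\le1$ by Lemma~\ref{l:max}. Let $\omega$ be the harmonic measure of $I_1$ in $D$.

\begin{proposition}\label{p:hm}
We have $|q(x)-\omega(x)|\to0$ as $d(x)\to\infty$, uniformly in $D,a,a'$ subject to (B).
\end{proposition}

\begin{proof}
Put $s=\rho\,|\hat F\hat G/F(a')|$. By Proposition~\ref{p:reg} and \eqref{e:dA}, the following hold on $B(y,\frac34d(y))$ when $d(y)$ is large, with an error $\eps$ that tends to $0$ as $d(y)\to\infty$:
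\begin{itemize}
\item $q$ is within $\eps s(y)$ of a harmonic function;
\item the oscillation of $q$ is comparable to $s(y)$, so that $s(y)\le C$;
\item $\log|\hat F\hat G|$ is within $\eps$ of a harmonic function of bounded oscillation.
\end{itemize}

Fix a large $R$. Put $Y_0=x$, and let $Y_{k+1}$ be uniform on the circle of radius $d(Y_k)/2$ about $Y_k$. Stop at the first time $\tau$ with $d(Y_\tau)<R$. Before $\tau$, the increments of $\log s(Y_k)$ are bounded. Their conditional mean is at most $-c$, because $\Delta\log\rho=-4\rho^{-2}$ and $\log|\hat F\hat G|$ is almost harmonic. Hence there is $\gamma\in(0,1)$ with
\[
\E\big[s(Y_{k+1})^\gamma\,\big|\,Y_k\big]\le(1-c)\,s(Y_k)^\gamma\qquad\text{on }\{k<\tau\}.
\]

From $Y_\tau$, follow the path of Lemma~\ref{l:last}. Let $q_*\in\{0,1\}$ be the boundary value at its end, and let $\mathcal E$ be the event that the exception in that lemma does not occur. Fix $m$. If $d(x)$ is large then $\tau>m$, and on $\mathcal E$ we have $|q(Y_m)-q_*|\le C(R)\sum_{k=m}^\tau s(Y_k)$. Since the left side is at most one,
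\begin{equation}\label{e:tail}
\E|q(Y_m)-q_*|\le C(R)(1-c)^m+\PP(\mathcal E^c).
\end{equation}

Now let $d(x)\to\infty$ with $R$ and $m$ fixed. Since $d(Y_k)\ge2^{-k}d(x)$, we have $\E q(Y_m)=q(x)+o(1)$.

Normalise $\Phi(x)=0$, and realise the $Y_k$ as positions of a Brownian motion. By Beurling's estimate, the exit point of this motion and the end of the path from $Y_\tau$ have images within $o(1)$ of $\Phi(Y_\tau)$, in probability. The image of the exit point is uniform on the circle, so it is unlikely to be near $\Phi(a)$ or $\Phi(a')$. Hence $\PP(\mathcal E^c)\to0$ and $\E q_*=\omega(x)+o(1)$. Finally let $m\to\infty$ in \eqref{e:tail}.
\end{proof}

\subsection{Identification of the limit}

Choose $a=a_\delta$ arbitrarily, and pass to a subsequence along which it converges, as a prime end, to some $\aaa\in\partial\Omega$. Choose $a'_\delta$ converging to a different point $\aaa'$. Multiply $F$ by a positive constant so that $|\hat F(0)|=1$. By Proposition~\ref{p:reg}, along a further subsequence,
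\[
\hat F(z/\delta)\to ie^{U(z)}
\]
locally uniformly in $\Omega$, with $U$ holomorphic. This is the subsequence in our theorems, and we define
\begin{equation}\label{e:u}
u=u_\aaa+2\chi\,\Im U .
\end{equation}
With $\varphi$ as in Section~\ref{s:T}, let
\[
k_U(z,\zeta;\eta)=\frac{e^{U(z)}}{\pi}\left(\frac{\bar\eta\,e^{-U(\zeta)}\varphi'(\zeta)}{\varphi(z)-\varphi(\zeta)}-\frac{\eta\,\overline{e^{-U(\zeta)}\varphi'(\zeta)}}{\varphi(z)-\overline{\varphi(\zeta)}}\right).
\]

\begin{theorem}\label{t:K}
Uniformly for $\delta b$ and $\delta w$ in compact subsets of $\Omega$,
\begin{equation}\label{e:K}
K^{-1}(b,w)-K_0^{-1}(b,w)=\delta\,\Re\left[\bar\eta_b\left(k_U(\delta b,\delta w;\eta_w)-\frac{\bar\eta_w}{\pi(\delta b-\delta w)}\right)\right]+o(\delta).
\end{equation}
The same holds for the inverse $K_T^{-1}$ on $T_\delta$, with $U=0$.
\end{theorem}

\begin{proof}
Let $\delta b\to z\in\Omega$ with $\eta_b$ fixed, and put $G=K^{-1}(b,\cdot)$. A primitive $A$ of $GKF$ has monodromy $F(b)$ around $b$. Its boundary values are locally constant, except for a jump at $a$. By Proposition~\ref{p:hm}, $q$ converges to the harmonic measure $\omega$ of an arc between $\aaa$ and $\aaa'$.

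\emph{Step 1: bounds on $A$.} Let $\Lambda$ be a small disc around $z$. Choose $t_0<t_1$ strictly between the extreme values of $\omega$ on $\Lambda$. By Lemma~\ref{l:max}, there is a simple path of faces $\gamma_0$ from $\partial\Lambda$ to $I_0$, outside $\Lambda$, on which $q<t_0$. There is likewise a path $\gamma_1$ to $I_1$ on which $q>t_1$.

Let $A_0$ be the branch of $A$ off $\Lambda\cup\gamma_1$ that vanishes on $I_0$. Let $A_1$ be the branch off $\Lambda\cup\gamma_0$ that vanishes on $I_1$. They agree on the side containing $a'$, and they differ by $\pm F(b)$ on the side containing $a$. Put
\[
m=1+|F(b)|+\max_{\partial\Lambda}|A_0|,\qquad m_j=\max_{\gamma_j}|A_j|.
\]
Compare $\pm A_0$ with a multiple of $q$, using Lemma~\ref{l:max}, and compare $\pm A_1$ with a multiple of $1-q$. Both $q$ and $1-q$ are bounded below on $\Lambda$, so
\[
|A_0|\le\Big(\frac{m_1}{t_1}+Cm\Big)q,\qquad |A_1|\le\Big(\frac{m_0}{1-t_0}+Cm\Big)(1-q).
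\]
In particular $m_0\le\frac{t_0}{t_1}m_1+Cm$ and $m_1\le\frac{1-t_1}{1-t_0}m_0+Cm$. Both ratios are less than one. Hence
\begin{equation}\label{e:A}
|A_0|\le Cmq,\qquad|A_1|\le Cm(1-q).
\end{equation}

\emph{Step 2: bounds on $G$.} Consider a small macroscopic ball in $\Omega\setminus\overline\Lambda$ on which $A$ has oscillation $O(m)$. By \eqref{e:A}, such balls cover $\Omega\setminus\overline\Lambda$. (If a ball meets $\gamma_0$ or $\gamma_1$, take it small enough that $\omega$ varies by less than $(t_1-t_0)/2$ on it. It then misses one of the two paths.)

Let $\ell(w)$ be the lattice distance from $w$ to the complement of the ball. Let $S=\max\ell|G|$, attained at $w$, and write $\ell=\ell(w)$. Then $|G|\le2S/\ell$ on $B(w,\ell/2)$. By the gradient estimate, $\hat G$ and $\hat F$ have relative variation $O(\eps)$ on $B(w,\eps\ell)$. If $\eps$ is a small constant and $\ell$ is large, then \eqref{e:dA} shows that $A$ has oscillation at least $cS$ there. If $\ell$ is bounded, the same conclusion holds because $w$ has a neighbour where $|F|\ge c$. So $S\le Cm$.

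Thus $|G|\le C\delta m$ on compact subsets of $\Omega\setminus\overline\Lambda$. The function $G-K_0^{-1}(b,\cdot)$ is holomorphic in a neighbourhood of $\Lambda$. By the maximum principle it is $O(\delta m)$ there too.

\emph{Step 3: the limit.} Along a subsequence, $\hat G/(\delta m)$ converges to a function $\mathfrak g$ that is holomorphic off $z$. Its singular part is $\bar\eta_b/(\pi(z-\zeta))$ multiplied by $\lim1/m$. By \eqref{e:dA}, $A/m$ converges to a primitive of $-\frac12\Re(e^U\mathfrak g\,d\zeta)$. By \eqref{e:A}, its branches are bounded near $\partial\Omega$, and its boundary values are locally constant, with a jump only at $\aaa$.

Suppose that $m\to\infty$. The limit of $A_0/m$ is then single-valued, harmonic and bounded, and it vanishes on $\partial\Omega\setminus\{\aaa,\aaa'\}$. So it is zero, which contradicts the definition of $m$. Hence $m$ is bounded.

The same uniqueness argument shows that the limit of $\hat G/\delta$ is determined by its singular part and this boundary behaviour. Put $\beta=\varphi(z)$ and $\alpha=\bar\eta_be^{U(z)}$. The function
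\[
\frac{e^{-U(\zeta)}\varphi'(\zeta)}{\pi}\left(\frac{\alpha}{\beta-\varphi(\zeta)}-\frac{\bar\alpha}{\bar\beta-\varphi(\zeta)}\right)
\]
has the right singular part. The corresponding primitive is $\frac1{2\pi}\Re[\alpha\log(\beta-\varphi)-\bar\alpha\log(\bar\beta-\varphi)]$, which has the right boundary behaviour. So this function is the limit. That is \eqref{e:K} away from the diagonal, and the maximum principle extends it to the diagonal.

For $T_\delta$, take $F=1$ on $B_1$ and $F=0$ on $B_0$, so that $\hat F=i$. The primitives are then ordinary discrete harmonic functions on $B_0$. Let $q$ be the discrete harmonic measure of an arc that ends at the removed vertex. It converges to $\omega$, and Steps 1--3 apply with the usual maximum principle. For smooth $\Omega$ this case is due to Kenyon \cite{K00}.
\end{proof}

In particular, $|K^{-1}(b,w)|$ and $|K_T^{-1}(b,w)|$ are at most $C/|b-w|$ on compact sets.

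\section{Convergence of the forest}\label{s:forest}

\subsection{Comparison of two forests}

\begin{lemma}\label{l:det}
Let $r<r'<1$. Let $\PP'$ and $\PP''$ be dimer measures on simply connected graphs that contain $\delta^{-1}\Omega_{r'}$, with unit weights in that set. Suppose that, uniformly in that set, their inverse Kasteleyn matrices differ from $K_T^{-1}$ by $O(\delta)$ and from each other by $o(\delta)$. Then, uniformly over all patterns $\mm$ of arrows on $B_0\cap\delta^{-1}\Omega_r$,
\[
\PP'(\mm)\le C\,\PP_T(\mm),\qquad|\PP'(\mm)-\PP''(\mm)|\le o(1)\,\PP_T(\mm).
\]
\end{lemma}

\begin{proof}
We may enlarge the set carrying the arrows. So let it be a set $V\subset B_0$ with connected complement, whose rescaled version stays in a compact subset of $\Omega_{r'}$. Write $y^+$ for the target of the arrow at $y$, and $w_y$ for its midpoint. Patterns containing a cycle have probability zero under all three measures, so assume that $\mm$ has none.

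\emph{The probabilities as determinants.} Let $L$ be four times the identity minus the adjacency matrix of the $B_0$ vertices of $T_\delta$, and let $\GG=L^{-1}$. For $x\in B_0$, the function $K_T^{-1}(x,\cdot)$ is holomorphic at the vertices of $B_1$. So it is a gradient on $B_0$, and in fact
\[
K(w_y,y)K_T^{-1}(x,w_y)=\GG(y,x)-\GG(y^+,x).
\]
For the same reason, the inverse matrix of $\PP'$ satisfies this identity in $\delta^{-1}\Omega_{r'}$ with $\GG+\mathsf r'$ in place of $\GG$. Normalise $\mathsf r'(0,x)=0$. Then $\mathsf r'$ is discrete harmonic in each variable, and bounded on compact sets. Define $\mathsf r''$ similarly. By hypothesis $\mathsf r'-\mathsf r''\to0$.

Let $\xi$ be a smooth cutoff, equal to one near $V$ and compactly supported in $\Omega_{r'}$. Put $\Pi'=L(\xi\mathsf r'\xi)L$, so that $\xi\mathsf r'\xi=\GG\Pi'\GG$. By harmonicity, $\Pi'$ is supported on $\mathcal A\times\mathcal A$. Here $\mathcal A$ is a neighbourhood of the support of $\nabla\xi$, which we may take to be an annulus around $V$ at macroscopic distance from it. By the gradient estimates,
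\begin{equation}\label{e:Pi}
|\Pi'|\le C\delta^4,\qquad|\Pi'-\Pi''|=o(\delta^4).
\end{equation}

Let $J$ be the matrix with rows $\mathbf 1_y-\mathbf 1_{y^+}$, and $E$ the matrix with columns $\mathbf 1_y$, for $y\in V$. Then
\[
\PP_T(\mm)=\det(J\GG E),\qquad \PP'(\mm)=\det\big(J(\GG+\GG\Pi'\GG)E\big).
\]
The first number is positive, since $\mm$ extends to a spanning tree. Therefore
\begin{equation}\label{e:ratio}
\frac{\PP'(\mm)}{\PP_T(\mm)}=\det\big(I+\Pi'(\GG-\GG_\mm)\big),\qquad
\GG_\mm=\GG-\GG E(J\GG E)^{-1}J\GG .
\end{equation}

\emph{A bound that is uniform in the pattern.} We have $J\GG_\mm=0$, and $L\GG_\mm=I$ on the rows outside $V$. So, for $y'\notin V$, the column $\GG_\mm(\cdot,y')$ is the Green function of the following walk. It moves as a simple random walk outside $V$, follows the arrows of $\mm$ inside $V$, and is killed on the boundary of $T_\delta$. This walk is killed almost surely, since $\mm$ has no cycle.

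Let $y'\in\mathcal A$. Let $B$ be a ball of radius $c/\delta$ about $y'$, well separated from $V$ and from the boundary, and let $B'$ be the concentric ball of half the radius. Let $\GG_B$ be the Green function of $B$, and $s=\max_{\partial B'}\GG_\mm(\cdot,y')$. From $\partial B$, the walk is killed before it visits $B'$ or $V$ with probability at least $c$, whatever $\mm$ is. Also $\GG_B(\cdot,y')\le C$ on $\partial B'$. Hence $s\le C+(1-c)s$. It follows that
\[
0\le\GG_\mm(\cdot,y')-\GG_B(\cdot,y')\le C .
\]
The same holds for $\GG$. So $|\GG-\GG_\mm|\le C$ on $\mathcal A\times\mathcal A$, uniformly in $\mm$.

\emph{Conclusion.} The determinant in \eqref{e:ratio} may be restricted to $\mathcal A$. It is then of the form $\det(I+N')$, where $N'$ has $O(\delta^{-2})$ rows and entries $O(\delta^2)$. By \eqref{e:Pi}, the entries of $N'-N''$ are $o(\delta^2)$. Expand both determinants in principal minors and apply Hadamard's inequality. The terms of order $k$ contribute at most $C^kk^{k/2}/k!$, and their difference at most $o(1)C^kk^{k/2}/k!$. Summing over $k$ proves the lemma.
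\end{proof}

\subsection{The weighted Temperleyan measure}

Let $g$ be as in Theorem~\ref{t:CM}. Choose $r'>r$ such that $g=u-u_\aaa$ near $\overline{\Omega_{r'}}$. Since $2\chi^2=1$, formula \eqref{e:u} gives $\chi g=\Im U$ there. Choose a complex function $\tilde U\in C_c^\infty(\Omega)$ with $\Im\tilde U=\chi g$ everywhere, and $\tilde U=U$ near $\overline{\Omega_{r'}}$. Give the edge $e=(w,b)$ of $T_\delta$ the weight $e^{\alpha_e}$, where
\[
\alpha_e=-2\delta\,\Re\left[\overline{(b-w)}\ \bar\partial\tilde U\Big(\delta\,\frac{b+w}2\Big)\right].
\]
Call the resulting measure $\tilde\PP$ and its Kasteleyn matrix $\tilde K$. The weights equal one in $\delta^{-1}\Omega_{r'}$.

Let the step from $f$ to $f'$ cross $e$ with $b$ on the left. Taylor's formula gives
\[
\alpha_e=-\big(\Re\tilde U(\delta b)-\Re\tilde U(\delta w)\big)-\chi\big(g(\delta f')-g(\delta f)\big)+O(\delta^3).
\]
The first term is a gauge transformation. The second is the coefficient of $\mathbf 1_e$ in $X_g$. There are $O(\delta^{-2})$ edges, so
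\begin{equation}\label{e:gauge}
d\tilde\PP/d\PP^g=1+O(\delta).
\end{equation}

\begin{lemma}\label{l:twist}
The asymptotics \eqref{e:K} hold for $\tilde K^{-1}$ in $\delta^{-1}\Omega_{r'}$.
\end{lemma}

\begin{proof}
Let $\delta w\to\zeta\in\overline{\Omega_{r'}}$ with $\eta_w$ fixed. Put $F=\tilde K^{-1}(\cdot,w)$ and $N=\tilde K-K$. Then
\begin{equation}\label{e:res}
F=K_T^{-1}(\cdot,w)-K_T^{-1}NF .
\end{equation}
The entries of $N$ are $O(\delta)$. They are supported in a compact set at positive distance from $\zeta$. Let $m$ be one plus the maximum of $|F|/\delta$ on this set.

By Theorem~\ref{t:K}, the kernel $K_T^{-1}$ is bounded by $C/|b-w|$ and converges off the diagonal. So $K_T^{-1}NF/(\delta m)$ is bounded and asymptotically equicontinuous on each sublattice. Along a subsequence, $\hat F/(\delta m)$ therefore converges off $\zeta$ to some function $\mathfrak f$.

For every complex number $\sigma$, the sum of $\varsigma\Re(\bar\varsigma\sigma)$ over $\varsigma\in\{\pm1,\pm i\}$ is $2\sigma$. It follows that
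\[
(NF)(w')=-4\delta^2m\,\Re\big(\eta_{w'}\,\mathfrak f\,\bar\partial\tilde U\big)+o(\delta^2m),
\]
with the right side evaluated at $\delta w'$. Each white sublattice has density $1/4$. So \eqref{e:res} becomes
\[
\mathfrak f(z)=\Big(\lim\frac1m\Big)k_0(z,\zeta;\eta_w)+\int k_0\big(z,\zeta';\overline{\mathfrak f\,\bar\partial\tilde U(\zeta')}\,\big)\,d^2\zeta' .
\]
Hence $\bar\partial\mathfrak f=\mathfrak f\,\bar\partial\tilde U$ off $\zeta$, and $\mathfrak f$ is purely imaginary on $\partial\Omega$ and vanishes at $\aaa$. Thus $e^{-\tilde U}\mathfrak f$ is meromorphic with the same boundary conditions. By Schwarz reflection, it is determined by its pole.

If $m\to\infty$ there is no pole, so $\mathfrak f=0$, which contradicts the definition of $m$. So $m$ is bounded, and $\hat F/\delta\to k_{\tilde U}(\cdot,\zeta;\eta_w)$. This equals $k_U$ near $\overline{\Omega_{r'}}$. The maximum principle extends the convergence to the diagonal.
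\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:CM}]
By Theorem~\ref{t:K} and Lemma~\ref{l:twist}, Lemma~\ref{l:det} applies to the measure on $D_\delta$ and to $\tilde\PP$. Sum over $\mm$ and use \eqref{e:gauge}.
\end{proof}

\subsection{Convergence of the branches}

\begin{lemma}\label{l:exp}
For every $g\in C_c^\infty(\Omega)$, the expectation $\E_T\exp(X_g-\E_TX_g)$ is bounded as $\delta\to0$.
\end{lemma}

\begin{proof}
Up to a constant, $X_g=\sum a_e\mathbf 1_e$ with $a_e=O(\delta)$. Put $v_e=e^{a_e}-1$, so that $\sum|v_e-a_e|\le C$. Then
\[
\E_T\exp\Big(\sum a_e\mathbf 1_e\Big)=\det(I+N),\qquad N(e,e')=v_eK(w_e,b_e)K_T^{-1}(b_{e'},w_e).
\]
We have $|N(e,e')|\le C\delta/(1+|e-e'|)$. So $\operatorname{tr}N^3$ and $\operatorname{tr}(N^*N)^2$ are bounded, by comparison with convergent integrals. Next, $\operatorname{tr}N=\E_T\sum a_e\mathbf 1_e+O(1)$. Finally,
\[
\operatorname{tr}N^2=\sum v_e^2\,\PP_T(e)-\operatorname{Var}\Big(\sum v_e\mathbf 1_e\Big)
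\]
is bounded, by Theorem~\ref{t:BLR}. We conclude with the inequality for regularised determinants \cite[Theorem 9.2]{S}:
\[
|\det(I+N)|\le\exp\Big(\operatorname{tr}N-\tfrac12\operatorname{tr}N^2+\tfrac13\operatorname{tr}N^3+C\operatorname{tr}(N^*N)^2\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:IG}]
Sum by parts in \eqref{e:tilt} and apply Theorem~\ref{t:BLR}. Under $\PP_T$, the variable $X_g-\E_TX_g$ converges to $\frac1{2\pi}(h_\Omega,-\Delta g)$, jointly with the branches and the field. Its exponential is uniformly integrable, by Lemma~\ref{l:exp} applied to $2g$.

So the limit under $\PP^g$ is the limit under $\PP_T$ weighted by this exponential. By the Cameron--Martin theorem, the weight shifts $h_\Omega$ by $g$. Flow lines are measurable functions of the field. Hence, under $\PP^g$, the branches converge to the flow lines of $h_\Omega+u_\aaa+g$.

Near $\overline{\Omega_r}$ this field is $h_\Omega+u$. For all but countably many $r$, stopping at the exit from $\Omega_r$ is almost surely continuous at the limiting curves. Theorem~\ref{t:CM}, used with a slightly larger $r$, transfers the convergence to $D_\delta$.
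\end{proof}

\section{Convergence of the winding field}\label{s:h}

\begin{proof}[Proof of Theorem~\ref{t:h}]
We start with the mean. The regular part of $k_U$ on the diagonal is
\[
\frac{\bar\eta}\pi\Big(U'-\frac{\varphi''}{2\varphi'}\Big)+\eta\,\sigma
\]
for a continuous function $\sigma$. By \eqref{e:K}, for $e=(w,b)$,
\[
\PP(e)-\frac14=\frac\delta\pi\Re\Big[(b-w)\Big(U'-\frac{\varphi''}{2\varphi'}\Big)\Big]+\delta\,\eta_w^2\,\Re[(b-w)\sigma]+o(\delta).
\]
Along a straight path of faces, the contribution of the second term to $\E h$ alternates in sign. The first term contributes the increments of $2\Im U-\arg\varphi'$. So $\E h$ converges to $u/\chi$ modulo constants.

Now let $\psi$ be supported in $\Omega_r$, with $\int\psi=0$. Up to a constant, $(h,\psi)=\sum a_e\mathbf 1_e$, where the $a_e$ are $O(\delta)$ and supported in $\delta^{-1}\Omega_{r'}$. Its $k$th cumulant is a fixed linear combination of the sums
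\[
\sum_{e_1,\dots,e_j}\ \prod_{l=1}^ja_{e_l}^{k_l}K(w_l,b_l)K^{-1}(b_l,w_{l+1}),\qquad k_l\geq1,\quad \sum_l k_l=k,\quad w_{j+1}=w_1.
\]
Replace the factors $K^{-1}$ by $\tilde K^{-1}$ one at a time. Each difference contains one factor $o(\delta)$ and an open chain of $j-1$ factors bounded by $C/|b_l-w_{l+1}|$. It is therefore at most
\[
C\,\delta^k\cdot o(\delta)\cdot\delta^{-2}\cdot\delta^{-(j-1)}=o(1).
\]
So the cumulants in $D_\delta$ and under $\tilde\PP$ differ by $o(1)$.

By \eqref{e:gauge}, Lemma~\ref{l:exp} and Theorem~\ref{t:BLR}, the centred moments under $\tilde\PP$ converge to those of $\chi^{-1}(h_\Omega,\psi)$. The same then holds in $D_\delta$, and a Gaussian law is determined by its moments.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:pw}]
We may take $\Psi=0$. By Proposition~\ref{p:bdd}, $\theta$ has bounded oscillation, so $\Im U$ is bounded.

Let $I$ be a closed arc of $\partial\Omega$ that contains neither $\aaa$ nor a limit of white corners. Let $I_\delta$ be a slightly longer arc of $\partial D_\delta$ with the same property. All the black vertices of $I_\delta$ lie in one sublattice, and the lifts $\theta_b$ of Lemma~\ref{l:zero} have a common value $\theta_I$.

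Add to $X$ the squares of the vertices of $I_\delta$. At their corners outside $D$, set the missing coordinate of $\hat F$ equal to zero. Since $KF=0$, the map $\hat F$ is still complex affine on the white squares, so Lemmas~\ref{l:deg} and~\ref{l:comp} remain valid. On the new squares $|\theta-\theta_I|<\pi/2$. On their outer boundary $\Gamma$ we have $\theta=\theta_I$.

Let $x\in\Omega$ be close to $I$. By Beurling's estimate, there is $\ell>0$ such that the component of $D_\delta\cap B(x/\delta,\ell/\delta)$ containing $x/\delta$ meets $\partial D_\delta$ only in $I_\delta$. The curve $\Gamma$ crosses every annulus about $x/\delta$ with radii between $Cd(x/\delta)$ and $\ell/\delta$. Use $\Gamma$ in place of the path in the proof of Proposition~\ref{p:reg}. Each time the radius is divided by four, the supremum of $|\theta-\theta_I|$ over the component is multiplied by at most $1-c$, up to an error $o(1)$.

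Let $\delta\to0$, and then let $x$ tend to $I$. We find that $\Im U=\lim\theta_I-\pi/2$ on $I$. The argument $\theta_I$ lies in $\pi/2+\pi\Z$ if the black vertices of $I_\delta$ are in $B_1$, and in $\pi\Z$ otherwise. By the proof of Lemma~\ref{l:zero}, it changes by $-\tau_w$ at each white corner $w$, and by an additional $\pi$ at $a$. Formula \eqref{e:u} gives the result.
\end{proof}

\begin{thebibliography}{BSST40}\small

\bibitem[BLR20]{BLR} N. Berestycki, B. Laslier and G. Ray. Dimers and imaginary geometry. \emph{Ann. Probab.} 48 (2020), 1--52.

\bibitem[BL23]{BL} N. Berestycki and M. Liu. Piecewise Temperleyan dimers and a multiple SLE$_8$. arXiv:2301.08513.

\bibitem[BGG26]{BGG} G. Borot, V. Gorin and A. Guionnet. Macroscopic asymptotics in discrete beta-ensembles and random tilings. arXiv:2601.16377.

\bibitem[BSST40]{BSST} R. L. Brooks, C. A. B. Smith, A. H. Stone and W. T. Tutte. The dissection of rectangles into squares. \emph{Duke Math. J.} 7 (1940), 312--340.

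\bibitem[CD26]{CD} D. Chelkak and Z. Deiman. Domino tilings of black-and-white Temperleyan cylinders. arXiv:2601.13332.

\bibitem[CLR23]{CLR} D. Chelkak, B. Laslier and M. Russkikh. Dimer model and holomorphic functions on t-embeddings of planar graphs. \emph{Proc. Lond. Math. Soc.} 126 (2023); arXiv:2001.11871.

\bibitem[Dub09]{D09} J. Dub\'edat. SLE and the free field: partition functions and couplings. \emph{J. Amer. Math. Soc.} 22 (2009), 995--1054.

\bibitem[Dub15]{D15} J. Dub\'edat. Dimers and families of Cauchy--Riemann operators I. \emph{J. Amer. Math. Soc.} 28 (2015), 1063--1167.

\bibitem[GGT06]{GGT} S. Gortler, C. Gotsman and D. Thurston. Discrete one-forms on meshes and applications to 3D mesh parameterization. \emph{Comput. Aided Geom. Design} 23 (2006), 83--112.

\bibitem[Hua26]{H26} J. Huang. Height fluctuation for lozenge tilings of polygons. arXiv:2609.04789.

\bibitem[Ken97]{K97} R. Kenyon. Local statistics of lattice dimers. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997), 591--618.

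\bibitem[Ken00]{K00} R. Kenyon. Conformal invariance of domino tiling. \emph{Ann. Probab.} 28 (2000), 759--795.

\bibitem[Ken01]{K01} R. Kenyon. Dominos and the Gaussian free field. \emph{Ann. Probab.} 29 (2001), 1128--1137.

\bibitem[Ken08]{K08} R. Kenyon. Height fluctuations in the honeycomb dimer model. \emph{Comm. Math. Phys.} 281 (2008), 675--709.

\bibitem[KPW00]{KPW} R. Kenyon, J. Propp and D. Wilson. Trees and matchings. \emph{Electron. J. Combin.} 7 (2000), R25.

\bibitem[KS04]{KS} R. Kenyon and S. Sheffield. Dimers, tilings and trees. \emph{J. Combin. Theory Ser. B} 92 (2004), 295--317.

\bibitem[LSW04]{LSW} G. Lawler, O. Schramm and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32 (2004), 939--995.

\bibitem[LP86]{LP} L. Lov\'asz and M. Plummer. \emph{Matching Theory}. North-Holland, 1986.

\bibitem[MS17]{MS} J. Miller and S. Sheffield. Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees. \emph{Probab. Theory Related Fields} 169 (2017), 729--869.

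\bibitem[Pom92]{P} Ch. Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.

\bibitem[Rus18]{R18} M. Russkikh. Dimers in piecewise Temperleyan domains. \emph{Comm. Math. Phys.} 359 (2018), 189--222.

\bibitem[Rus21]{R20} M. Russkikh. Dominos in hedgehog domains. \emph{Ann. Inst. Henri Poincar\'e D} 8 (2021), 1--33.

\bibitem[Sim05]{S} B. Simon. \emph{Trace Ideals and Their Applications}, second edition. Amer. Math. Soc., 2005.

\end{thebibliography}
\end{document}
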